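\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\mR}{\mathcal R}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ra}{{\rm a}}
\newcommand{\rb}{{\rm b}}
\newcommand{\rh}{{\rm h}}
\newcommand{\rt}{{\rm t}}
\newcommand{\rL}{{\rm L}}
\newcommand{\rR}{{\rm R}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\End}{{\rm End}}
\newcommand{\kp}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vi}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\src}{\mathsf s}
\newcommand{\bvi}{\boldsymbol\varphi}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bN}{\mathbf N}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
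\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Generalized hydrodynamics and the steady heat current of the XXZ chain out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from the Heisenberg dynamics of the infinite XXZ spin chain, we derive the nonlinear Euler equations known as generalized hydrodynamics. The result holds for all anisotropies $|\Delta|\ge1$ and $|\Delta|=\cos(\pi/p)$, for all macroscopic times, and for all initial states with a macroscopic charge profile. Neither local equilibrium nor the string hypothesis is assumed. For two half chains prepared at different temperatures, we obtain the exact heat current carried by every nonequilibrium steady state, and we show that the entropy production is strictly positive. The proof probes the chain with a movable integrable impurity which is tuned close to a resonance.
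\end{abstract}

\section{Introduction}

A basic task of quantum statistical mechanics is to describe what happens when two infinite bodies at different temperatures are put into contact. Ruelle \cite{R} formulated it as the problem of determining the nonequilibrium steady states (NESS) of a $C^\ast$-dynamical system. For the XY spin chain, it was solved by Araki and Ho \cite{AH} and by Aschbacher and Pillet \cite{AP}. There, right moving modes are distributed according to the left temperature, and left moving modes according to the right one. Aschbacher \cite{A} showed how this left mover--right mover structure is modified by an impurity and how it enters the decay of correlations. These works rest on the equivalence of the XY chain with a free Fermi gas. Weak interactions confined to a bounded region can be added, see, for example, Fr\"ohlich {\it et al.} \cite{FMU} and Cornean {\it et al.} \cite{CMP}, but the reservoirs then remain free.

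The standard model in which the fermions interact everywhere is the XXZ chain. For this model, Bertini {\it et al.} \cite{BCDF} predicted that the left mover--right mover structure survives, with velocities which depend on the state and have to be found self-consistently. Castro-Alvaredo {\it et al.} \cite{CDY} made the same prediction for integrable field theories, and Piroli {\it et al.} \cite{PDCBF} treated the gapped chain. The underlying theory, called generalized hydrodynamics, is an infinite system of nonlinear Euler equations. Its unknowns are the densities of Bethe strings, or, by a duality found by Ilievski {\it et al.} \cite{IQDB}, those of the quasilocal charges of Ilievski {\it et al.} \cite{IMP}. It is obtained by postulating that the chain relaxes locally to a generalized Gibbs state.

Rigorous results of this kind are available for classical systems, see Boldrighini {\it et al.} \cite{BDS} for hard rods, Croydon and Sasada \cite{CS} for the box-ball system, and Aggarwal \cite{Ag} for the effective velocities of the Toda lattice. For the XXZ chain, Borsi {\it et al.} \cite{BPP} and Pozsgay \cite{P} derived the predicted mean currents in Bethe eigenstates. This does not control states which evolve in time. Doyon derived linearized Euler equations for general chains in terms of an abstract space of charges \cite{D2}, and lower bounds on steady currents under assumptions on the profiles \cite{D1}. The derivation of nonlinear Euler equations from quantum dynamics by Nachtergaele and Yau \cite{NY} is conditional on an ergodic hypothesis. We know of no earlier derivation of the Euler equations of the XXZ chain, or of its steady heat current, for any anisotropy $\Delta\ne0$.

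In the present paper, we prove both for $|\Delta|\ge1$, which includes the isotropic Heisenberg chain, and for $|\Delta|=\cos(\pi/p)$. Theorem \ref{thm:ghd} states that generalized hydrodynamics holds for all macroscopic times and for every sequence of initial states whose charges obey a law of large numbers. Theorem \ref{thm:ness} gives the heat current in every two-temperature NESS and shows that it flows from hot to cold. We do not treat the remaining values of $\Delta$ or the transport of magnetization. Nor do we prove that the NESS is unique on all local observables.

Our method breaks translation invariance on purpose. We insert an integrable impurity of the type introduced by Andrei and Johannesson \cite{AJ}. It can be moved through space-time by unitaries, and the derivative of this motion w.r.t.\ the rapidity of the impurity measures the charge crossed on the way. We then use a pair of impurities with complex conjugate rapidities. The pair remains unitary up to a resonance, at which it splits into a transparent and a scattering part. Near the resonance, it switches between the two only rarely. This forces the density and the current of holes to be the same fraction of the density and the current of available states, which is the equation of state of generalized hydrodynamics. The argument works in operator norm, and this is why no ergodic hypothesis is needed. Bethe vectors are not used.

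Section \ref{sec:setting} introduces the chain, its charges, and the initial states. The Euler equations are derived in Section \ref{sec:euler}, and the heat current is computed in Section \ref{sec:ness}. The appendices contain the algebraic input from the literature, the construction of the height observables, a comparison principle, and the profile of a Gibbs state.

\section{Nonequilibrium setting}
\label{sec:setting}

Let $\fA$ be the quasilocal $C^\ast$ algebra of spins $1/2$ on $\Z$, and let $\omega_\uparrow$ be the state with all spins up, with GNS vector $\Omega_\uparrow$.

\begin{definition}[Dynamics]
The XXZ dynamics $\tau^t\in{\rm Aut}(\fA)$ is generated by the formal Hamiltonian $H:=\sum_xh_x$, where
\begin{equation}
h_x:=-\tfrac14\big\{\sigma_1^{(x-1)}\sigma_1^{(x)}+\sigma_2^{(x-1)}\sigma_2^{(x)}+\Delta\,(\sigma_3^{(x-1)}\sigma_3^{(x)}-1)\big\}.
\end{equation}
The heat current from left to right is $j:=\ii[h_0,h_1]$. For $X=(x,t)\in\Z\times\R$, we write $\tau^X$ for $\tau^t$ composed with the translation by $x$, and $|X|:=1+|x|+|t|$.
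\end{definition}

Identities which contain $H$ are to be read in a large box with open ends, followed by the infinite volume limit. Integer parts are understood wherever a site is needed.

\begin{assumption}[Anisotropy]
We have $\Delta=\cos\gamma$, where either $\gamma=\pi/p$ with an integer $p\ge2$, or $\gamma\in\ii[0,\infty)$. In the second case, we set $p:=\infty$.
\end{assumption}

\begin{remark}
The case $p=2$ is the isotropic XY chain of \cite{A} without impurity. Rotating every second spin by $\pi$ about the third axis maps $H$ to $-H$ with $\Delta$ replaced by $-\Delta$. Since we admit times and inverse temperatures of both signs, all signs of $H$ and $\Delta$ are covered.
\end{remark}

We set $[u]:=\sin(\gamma u)/\sin\gamma$ and $\kp:=\sin\gamma/(2\gamma)$, with limits taken at $\gamma=0$. A prime on a function of the rapidity $\la$ denotes its derivative, and $*$ is the convolution in $\la\in\R$.

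\begin{definition}[Kernels]
For $1\le n<p$, let $g_n:=2$ if $n=p-1$, let $g_n:=1$ otherwise, and set
\begin{equation}
d_n(\la):=\frac{[\ii\la-n/2]}{[\ii\la+n/2]},\qquad
a_n:=\frac{\ii}{2\pi}\frac{d_n'}{d_n}=\frac\gamma\pi\,\frac{\sin n\gamma}{\cosh2\gamma\la-\cos n\gamma}>0 .
\end{equation}
Let $s_\eta(\la):=(4\eta\cosh(\pi\la/2\eta))^{-1}$ and $s:=s_{1/2}$. On families $f=(f_n)_{1\le n<p}$ of functions of $\la$, we define
\begin{equation}
(Kf)_n:=s*(g_{n-1}f_{n-1}+g_{n+1}f_{n+1}),
\end{equation}
where terms with index $0$ or $p$ are omitted. The family $\src$ has $\src_n:=0$ for $n\ge2$, whereas $\src_1:=s$ if $\Delta\le1$, and $\src_1:=\sum_{k\in\Z}s(\cdot+k\pi/|\gamma|)$ if $\Delta>1$.
\end{definition}

We have $\int s_\eta=1/2$ and $|\src_1'|\le\pi\src_1$. With $A_n(x,t):=xa_n+\kp ta_n'$ and the same omissions, Fourier transformation gives
\begin{equation}
\label{bare}
A_n-s*(A_{n-1}+A_{n+1})=x\src_n+\kp t\src_n'.
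\end{equation}
A family is called bounded if it is bounded uniformly in $n$ and $\la$. A map $F$ on families is called {\it admissible} if $F(f)_n(\la)=F_{n,\la}(f_n(\la))$, where $F_{n,\la}:\R\to\R$ is nondecreasing, $1$-Lipschitz, and measurable in $\la$.

\begin{definition}[Charges]
\label{def:charges}
For finite $n$ with $0\le n\le p$, let $V_n$ have the orthonormal basis $v_0,\dots,v_n$, and set $S^3v_k:=(n/2-k)v_k$, $S^+v_k:=\sqrt{[k][n+1-k]}\,v_{k-1}$, and $S^-:=(S^+)^\ast$. The Lax operator on $V_n\otimes\C^2$ is
\begin{equation}
\label{lax}
L^{(n)}(\la):=\frac1{[\frac{n+1}2+\ii\la]}\begin{bmatrix}[\frac12+\ii\la+S^3]&S^-\\ S^+&[\frac12+\ii\la-S^3]\end{bmatrix}.
\end{equation}
For any invertible $L(\la)$ on a space $V\otimes\C^2$, let $L_x$ be its copy acting on $V$ and the site $x$. For $x\le y$, we set
\begin{equation}
T[x,y):=L_{y-1}\cdots L_x,\qquad Q[x,y):=\frac1{2\pi\ii}\,\tr_V\big(T[x,y)^{-1}\,T[x,y)'\big),
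\end{equation}
where $\tr_V$ is the normalized partial trace, and $Q[y,x):=-Q[x,y)$. The charges $Q_n$ are those of $L=L^{(n)}$.
\end{definition}

\begin{remark}
These are open interval versions of the charges of \cite{IMP,IQDB}. Since $L^{(1)}(0)$ is the flip, the energy is among them,
\begin{equation}
\label{energy}
\sum_{0<y\le x}h_y=-2\pi\kp\,Q_1[0,x)\big|_{\la=0}+O(1).
\end{equation}
\end{remark}

\begin{definition}[Profile]
Let $(\omega^m)_{m\in\N}$ be states on $\fA$. Selfadjoint $B_m\in\fA$ converge to $b\in\R$ in mean square if $\omega^m((B_m-b)^2)\to0$. The states have the profile $q$ if, for all $1\le n<p$ and $x,\la\in\R$, the observables $m^{-1}Q_n[0,mx)$ converge in mean square to $q_n(x,\la)$.
\end{definition}

By Lemma \ref{lem:height} below, the charges are additive up to bounded errors. Hence, every state which is ergodic under translations has a profile, and so have macroscopic concatenations of such states. The main example is the following one.

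\begin{definition}[NESS]
\label{def:ness}
The initial state $\omega_0$ is the product of the KMS state of a left half chain at inverse temperature $\beta_\rL$, of any state of a finite sample, and of the KMS state of the remaining right half chain at $\beta_\rR$. A NESS is a weak-$\ast$ limit point of $t^{-1}\int_0^t\dd u\;\omega_0\circ\tau^u$ as $t\to\infty$.
\end{definition}

\section{Euler scale asymptotics}
\label{sec:euler}

All estimates in this section are in operator norm and uniform in $\la\in\R$, unless a state is mentioned. Superscripts $\ra,\rb$ label two auxiliary spaces.

\begin{definition}[Impurity]
An impurity is a smooth function $\la\mapsto L(\la)$ with values in the unitaries on $V\otimes\C^2$, where $\dim V<\infty$, such that $L'$ and $L''$ are bounded and
\begin{align}
\label{I1}
[h_x,L_xL_{x-1}]&=-\ii\kp\,(L_x'L_{x-1}-L_xL_{x-1}'),\\
\label{I2}
\check R(\la-\mu)\,L^\ra(\la)L^\rb(\mu)&=L^\ra(\mu)L^\rb(\la)\,\check R(\la-\mu),
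\end{align}
for some $\check R$ on $V\otimes V$ which is smooth near $0$ and has $\check R(0)=1$. It is normalized if some vector $v\otimes{\uparrow}$ is an eigenvector of all $L(\la)$ with eigenvalue $\pm1$.
\end{definition}

By Appendix \ref{app:lax}, the $L^{(n)}$ with $n<p$ are normalized impurities. Equation \eqref{I1}, which goes back to Sutherland \cite{S}, says that the two expressions
\begin{equation}
\label{M}
M_x:=L_x^{-1}h_xL_x-h_x+\ii\kp L_x^{-1}L_x'
=L_{x-1}h_xL_{x-1}^{-1}-h_x+\ii\kp L_{x-1}'L_{x-1}^{-1}
\end{equation}
agree. The operator $H+M_x$ is the Hamiltonian with the impurity on the bond $(x-1,x)$, and \eqref{M} gives
\begin{equation}
\label{move}
L_x(H+M_x)=(H+M_{x+1})L_x .
\end{equation}
For $y\le x$, we define the following elements of $\End(V)\otimes\fA$,
\begin{equation}
U_y(x,t):=\e^{\ii tH}\,T[y,x)\,\e^{-\ii t(H+M_y)},\qquad
\Phi_y(X):=\frac1{2\pi\ii}\,U_y(X)^{-1}U_y(X)'.
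\end{equation}
For instance, the scalar impurity $d_n$ has $M_x=2\pi\kp a_n$ and $\Phi_y(X)-\Phi_y(0)=-A_n(X)$.

By \eqref{move}, $U_y(x,t+u)=\tau^t(U_{y_1}(x,u))\,U_y(y_1,t)$ for $y\le y_1\le x$. Hence, for $X=(x,t)$, $r\ge|Y|$, and $y\le x-r$,
\begin{equation}
\label{cocycle}
\Phi_y(X+Y)-\Phi_y(X)=U^{-1}\,\tau^X\big(\Phi_{-r}(Y)-\Phi_{-r}(0)\big)\,U,
\end{equation}
where $U:=U_y(x-r,t)=\tau^t(T[y,x-r))\,U_y(y,t)$. If $B\in\fA$ is supported in $[-r,r]$, then $\tau^X(B)$ commutes with the first factor of $U$. The second factor is the translate by $y$ of a fixed quasilocal element, and so
\begin{equation}
\label{far}
\lim_{y\to-\infty}\|[U,\tau^X(B)]\|=0 .
\end{equation}
The first step is that the increments of $\Phi_y$ act almost trivially on $V$.

\begin{lemma}[Height]
\label{lem:height}
For every impurity, there are constants $c,C$ and selfadjoint $\vi(X)\in\fA$, continuous in $\la$, with $\vi(x,0)=Q[0,x)$ and the following properties.
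\begin{enumerate}
\item[(a)] $\vi(X)$ is supported in $[-c|X|,c|X|]$, $\|\vi(X)\|\le c|X|$, and $\|\Phi_y(X)-\Phi_y(0)-\vi(X)\|\le C$ for all $y\le-c|X|$.
\item[(b)] $\|\vi(X+Y)-\vi(X)-\tau^X(\vi(Y))\|\le C$.
\item[(c)] If the impurity is normalized, then $\|\vi(X)\Omega_\uparrow\|\le C$.
\end{enumerate}
The constant $c$ depends only on $\Delta$ and on bounds for $L'$ and $L''$.
\end{lemma}

\begin{proof}
See Appendix \ref{app:height}.
\end{proof}

We call $\vi$ the height. Its increments are charges in the space direction and integrated currents in the time direction. The height of $L^{(n)}$ is denoted by $\vi_n$, and $\vi_0:=\vi_p:=0$. For these, $c$ is independent of $n$.

We next construct the impurity on which the proof is based.

\begin{lemma}[Resonant impurity]
\label{lem:res}
For $1\le n<p$ and $0<\eta<1/2$, there is a normalized impurity $L^{(n,\eta)}$ on $V_n\otimes V_n$, with height $\vi_{n,\eta}$, which has the following properties.
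\begin{enumerate}
\item[(a)] Its first two derivatives are bounded uniformly in $\eta$. Along a sequence $\eta\to1/2$, it converges uniformly, with two derivatives, to
\begin{equation}
\label{split}
d_n\oplus L^{(n-1),\ra}L^{(n+1),\rb},
\end{equation}
up to a constant unitary change of basis in the auxiliary space.
\item[(b)] For fixed $\eta$, we have $\vi_n(X)=s_\eta*\vi_{n,\eta}(X)+o(|X|)$. Up to $o(1)$, the functions $\la\mapsto\vi_{n,\eta}(X)/|X|$ are Lipschitz uniformly in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=L^{(n)}$, and let $\check R$ be as in Theorem \ref{thm:fusion} of Appendix \ref{app:lax}. For $|\eta|<1/2$, the matrix $\check R(-2\ii\eta)$ is selfadjoint and invertible, and it equals $1$ at $\eta=0$. It is therefore positive. With its square root $B_\eta$, we set
\begin{equation}
\label{pair}
L^{(n,\eta)}(\la):=B_\eta\,L^\ra(\la-\ii\eta)L^\rb(\la+\ii\eta)\,B_\eta^{-1}.
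\end{equation}
This is unitary, by \eqref{I2} and $L(\xi)^\ast=L(\bar\xi)^{-1}$. It fixes $v_0\otimes v_0\otimes{\uparrow}$, and it satisfies \eqref{I1} and \eqref{I2} by Lemma \ref{lem:prod} of Appendix \ref{app:height}.

(a) The denominator $[\frac{n+1}2+\eta+\ii\la][\frac{n+1}2-\eta+\ii\la]$ of \eqref{pair} has no real zero for $|\eta|\le1/2$. The numerator is a Laurent polynomial of degree at most two in $\e^{\gamma\la}$, or a polynomial in $\la$ if $\gamma=0$. Although $B_\eta^{-1}$ diverges, unitarity keeps the coefficients of the numerator bounded. This gives the uniform bounds, and convergence along a sequence to some unitary $L^\infty$.

View the four $\End(V_n\otimes V_n)$-valued entries of $L^\infty(\la)$, for all $\la\in\R$, as a representation of a free algebra. By unitarity, the orthogonal complement of an invariant subspace is invariant, so the representation is semisimple. The same holds for \eqref{split}. Traces of words do not depend on $B_\eta$, and they are the matrix elements of inhomogeneous transfer matrices. By \eqref{Tsystem}, the two representations thus have the same character, and they are equivalent. The unitary factor in the polar decomposition of an intertwiner is again an intertwiner.

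(b) Let $\xi=\la+\ii\eta$ and $x>0$. Let $T_\eta$ and $T$ be the monodromies of $L^{(n,\eta)}$ and $L$ on $[0,x)$, and set $D(\xi):=(2\pi\ii)^{-1}T(\xi)^{-1}T'(\xi)$. We have $T_\eta=B_\eta T^\ra(\bar\xi)T^\rb(\xi)B_\eta^{-1}$. Since $T_\eta$ is unitary, the terms in which $B_\eta^{\pm1}$ is differentiated are bounded in $x$, and we get
\begin{equation}
\label{CR}
\frac1{2\pi\ii}\,T_\eta^{-1}\partial_\la T_\eta-\frac\ii{2\pi\ii}\,T_\eta^{-1}\partial_\eta T_\eta
=2B_\eta D^\rb(\xi)B_\eta^{-1}+O(1),
\end{equation}
locally uniformly in $|\eta|<1/2$. The left side is $O(x)$, since $T_\eta$ is a product of $x$ unitaries. Hence, the holomorphic function $D-Q_n[0,x)$ is $O(x)$ on closed substrips of $|{\rm Im}\,\xi|<1/2$. On the real line, it is $O(1)$ by \eqref{space}. By the three lines theorem, it is $o(x)$ on every closed substrip. The selfadjoint part of \eqref{CR} now yields
\begin{equation}
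\vi_{n,\eta}(x,0)=Q_n[0,x)(\la+\ii\eta)+Q_n[0,x)(\la-\ii\eta)+o(x).
\end{equation}
For $f$ bounded and holomorphic near $|{\rm Im}\,\xi|\le\eta$, Cauchy's formula reads $f(\xi)=\int\dd\mu\;s_\eta(\xi-\mu)(f(\mu+\ii\eta)+f(\mu-\ii\eta))$. Thus, for $\eta<\eta_1<1/2$, the relations
\[
\vi_n=s_\eta*\vi_{n,\eta}+o(|X|),\qquad \vi_{n,\eta}=\big(2\,{\rm Re}\,s_{\eta_1}(\cdot+\ii\eta)\big)*\vi_{n,\eta_1}+o(|X|)
\]
hold for $t=0$. By Lemma \ref{lem:rigid} of Appendix \ref{app:height}, they hold for all $X$. The second kernel has an integrable derivative, which gives the Lipschitz property.
\end{proof}

From now on, $\eta$ tends to $1/2$ along one sequence which serves for all $n$. The observables
\begin{equation}
\label{ZN}
Z_n:=A_n+\vi_{n-1}+\vi_{n+1},\qquad N_{n,\eta}:=(A_n+\vi_{n,\eta})/g_n
\end{equation}
will count the available states and the holes of type $n$. We also use the matrix version $\Psi_y:=(A_n+\Phi_y)/g_n$ of $N_{n,\eta}$, where $\Phi_y$ belongs to $L^{(n,\eta)}$.

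\begin{lemma}[Slow switching]
\label{lem:slow}
Fix $n$ and $\eps>0$. Let $\ell\in\N$ be large, and then $\eta$ close to $1/2$. For every $X$, every $\la$, and all sufficiently negative $y$, there is a selfadjoint $\Pi_X$ with spectrum in $\{0,\frac12,1\}$ such that, for the four points $Y\in\{0,\ell\}^2$ and $W:=Z_n(X+Y)-Z_n(X)$,
\begin{equation}
\label{slow}
\|\Psi_y(X+Y)-\Psi_y(X)-\Pi_XW\|+\|[\Pi_X,W]\|\le\eps\ell .
\end{equation}
\end{lemma}

\begin{proof}
We first compute the heights of the summands of \eqref{split}. That of $d_n$ is $-A_n$. If $n<p-1$, that of the second summand is $-A_n+Z_n+o(|X|)$ by Lemma \ref{lem:prod}. If $n=p-1$, then, by \eqref{Vp}, the second summand splits further into $\pm L^{(p-2)}\sigma_3$ and $-d_n^{-1}L^{(p-2),\ra}L^{(p-2),\rb}$. Their heights are $-A_n+Z_n$ and $-A_n+2Z_n$, up to $o(|X|)$.

Let $\Pi$ act as $k/g_n$ on the summands of height $-A_n+kZ_n$. By Lemma \ref{lem:height}(a), if $r$ is a large multiple of $\ell$, the limit \eqref{split} satisfies
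\begin{equation}
\label{cell}
\|\Psi_{-r}(Y)-\Psi_{-r}(0)-\Pi Z_n(Y)\|\le\eps\ell/4
\end{equation}
for large $\ell$. At fixed $\ell$ and $r$, the operator $\Psi_{-r}(Y)$ is uniformly continuous in $(L,L',L'')$ on bounded sets. By Lemma \ref{lem:res}(a), the impurity $L^{(n,\eta)}$ therefore satisfies \eqref{cell} with $\eps\ell/2$ if $\eta$ is close to $1/2$. We insert this into \eqref{cocycle} and set $\Pi_X:=U^{-1}\Pi U$. By Lemma \ref{lem:height}(b), $W=\tau^X(Z_n(Y))+O(1)$, with a constant independent of $\ell$ and $\eta$. The assertion follows from \eqref{far}.
\end{proof}

In order to pass to the Euler scale, we fix a free ultrafilter on $\N$. Let $\fB$ be the $C^\ast$ algebra of bounded sequences in $\fA$, modulo those whose norm tends to zero along the ultrafilter. For $X\in\R^2$, we denote the class of $m^{-1}\vi(mX)$ by $\bvi(X)$, and we define $\bZ_n$ and $\bN_{n,\eta}$ likewise. These functions are Lipschitz in $X$, uniformly in $\eta$. By Lemma \ref{lem:res}(b), they are norm continuous in $\la$, and
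\begin{equation}
\label{conv}
\bvi_n=s_\eta*(g_n\bN_{n,\eta}-A_n).
\end{equation}
Stieltjes integrals of Lipschitz functions along segments exist as norm limits of Riemann sums. We write $B_1\circ B_2:=(B_1B_2+B_2B_1)/2$.

The following proposition is the equation of state. It does not refer to any state of the chain.

\begin{proposition}[Vanishing Jacobian]
\label{prop:jac}
There are numbers $\eps_n(\eta)$, tending to zero as $\eta\to1/2$, such that for all $\la$, $t$, $x<y$, and all rectangles $\mR\subset\R^2$ with sides parallel to the axes,
\begin{gather}
\label{pauli}
-\eps_n(\eta)\le\frac{\bN_{n,\eta}(y,t)-\bN_{n,\eta}(x,t)}{y-x}\le\frac{\bZ_n(y,t)-\bZ_n(x,t)}{y-x}+\eps_n(\eta),\\
\label{jac}
\Big\|\oint_{\partial\mR}\bZ_n\circ\dd\bN_{n,\eta}\Big\|\le\eps_n(\eta)\,{\rm area}(\mR).
\end{gather}
\end{proposition}

\begin{proof}
Let $\eps,\ell,\eta$ be as in Lemma \ref{lem:slow}. Below, $C$ is independent of all three. On any finite set of points, and for $y$ sufficiently negative, the increments of $\Psi_y$ and $N_{n,\eta}$ differ by at most a constant $C_\eta$.

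We start with \eqref{jac}. To an oriented edge $(X_1,X_2)$ of the grid $(\ell\Z)^2$, we assign
\[
\tfrac12\big(Z_n(X_1)+Z_n(X_2)\big)\circ\big(\Psi_y(X_2)-\Psi_y(X_1)\big).
\]
The sum around the cell with lower left corner $X$ does not change if $Z_n(X_i)$ is replaced by $W_i:=Z_n(X_i)-Z_n(X)$, whose norm is at most $C\ell$. By \eqref{slow}, this sum is within $C\eps\ell^2$ of
\[
\tfrac12\Pi_X\sum_{\rm edges}(W_1+W_2)\circ(W_2-W_1)=\tfrac12\Pi_X\sum_{\rm edges}(W_2^2-W_1^2)=0 .
\]
We add up the cells in $m\mR$. Interior edges cancel, so the sum along the boundary has norm at most $C\eps m^2\,{\rm area}(\mR)$. By the Lipschitz bounds, coarsening this sum to mesh $\delta m$ changes it by $O(\delta m^2)$. Replacing $\Psi_y$ by $N_{n,\eta}$ then costs $O(C_\eta m/\delta)$. We divide by $m^2$ and let $m\to\infty$ and $\delta\to0$.

We turn to \eqref{pauli}. Let $\mu_n:=\limsup_{x\to\infty}x^{-1}\sup_\la\|Z_n(x,0)_-\|$, where the subscript denotes the negative part. The family $\mu$ is bounded. Since $\Pi_X^{1/2}$ is a fixed polynomial in $\Pi_X$, the increment of $\Psi_y$ in \eqref{slow} is within $C\eps\ell$ of $\Pi_X^{1/2}W\Pi_X^{1/2}$. Summing along a row, we find
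\[
N_{n,\eta}(x,0)\ge-(\mu_n+C\eps)\,x-o(x).
\]
We use this for $n\pm1$ in Lemma \ref{lem:res}(b) and \eqref{ZN}, and we let $\eta\to1/2$ and $\eps\to0$. In view of \eqref{bare} and $\src\ge0$, this gives $\mu\le K\mu$. Hence, $\mu=0$ by Lemma \ref{lem:comp} of Appendix \ref{app:comp}. The first inequality in \eqref{pauli} follows, since $\tau^X$ preserves the order. The second one is obtained in the same way from $1-\Pi_X\ge0$.
\end{proof}

We can now state the main result.

\begin{thm}[Generalized hydrodynamics]
\label{thm:ghd}
Let the states $(\omega^m)$ have the profile $q$.
\begin{enumerate}
\item[(a)] There are unique $\nu^0_n(x)\in L^\infty(\R)$ with $q_n(x)=s*(g_n\nu^0_n(x)-xa_n)$. With $z^0(x):=x\src+K\nu^0(x)$, there is an admissible $F$ such that $\nu^0(x)=F(z^0(x))$ for all $x$.
\item[(b)] For any such $F$ and all $(x,t)\in\R^2$, the equation
\begin{equation}
\label{fix}
z=x\src+\kp t\src'+KF(z)
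\end{equation}
has exactly one bounded solution $z(x,t)$. With $\nu:=F(z)$, we have, in mean square and for all $n$ and $\la$,
\begin{equation}
\label{lln}
\lim_{m\to\infty}m^{-1}\vi_n(mx,mt)=s*\big(g_n\nu_n(x,t)-A_n(x,t)\big).
\end{equation}
\item[(c)] The densities $\rho^\rt:=\partial_xz$ and $\rho^\rh:=\partial_x\nu$ satisfy $0\le\rho^\rh\le\rho^\rt$ and, in mean square,
\begin{equation}
\label{lln2}
\lim_{m\to\infty}m^{-1}\tau^{mt}\big(Q_n[mx_1,mx_2)\big)=\int_{x_1}^{x_2}\dd x\;s*\big(g_n\rho^\rh_n(x,t)-a_n\big).
\end{equation}
There are velocities $|v_n(x,t,\la)|\le\pi\kp$ such that, in the sense of distributions,
\begin{gather}
\label{ghd1}
\partial_t\rho^\rh+\partial_x(v\rho^\rh)=0,\qquad \partial_t\rho^\rt+\partial_x(v\rho^\rt)=0,\\
\label{ghd2}
\rho^\rt=\src+K\rho^\rh,\qquad v\rho^\rt=-\kp\src'+K(v\rho^\rh).
\end{gather}
\end{enumerate}
\end{thm}

\begin{remark}
In the language of the Bethe ansatz, $\rho^\rh_n$ and $\rho^\rt_n-\rho^\rh_n$ are the densities of holes and of strings of length $n$, and \eqref{ghd1}--\eqref{ghd2} are the equations of \cite{BCDF,PDCBF}. For finite $p$, the function $2\rho^\rh_{p-1}$ is the combination of the last two string species which is invariant under spin flip.
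\end{remark}

\begin{remark}
The reduction of the Euler equations to a fixed point problem such as \eqref{fix} is due to Doyon {\it et al.} \cite{DSY} and H\"ubner and Doyon \cite{HD}. The passage from small to large rectangles in Proposition \ref{prop:jac} is a discrete form of the weak continuity of Jacobians used in compensated compactness.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:ghd}]
Let $\omega$ be the state on $\fB$ given by the limit of the $\omega^m$ along the ultrafilter. We work in its GNS representation, with cyclic vector $\Omega$. In this proof, $\bvi$ stands for any of the $\bvi_n$ and $\bvi_{n,\eta}$.

{\it Step 1: Fixed time.}
Let $\fB_t$ be the unital $C^\ast$ algebra generated by the increments $\bvi(y,t)-\bvi(x,t)$. By Lemma \ref{lem:height}(b), the charge of an interval of length $m$ is a sum of charges of disjoint blocks of length $\ell$, up to $O(m/\ell+\ell)$. Hence, $\fB_t$ is commutative. It is separable, and we view its elements as random variables w.r.t.\ $\omega$.

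Consider a realization at $t=0$. For each $x$, the functions $\bN_{n,\eta}$ of $\la$ are bounded uniformly in $\eta$. By \eqref{conv}, every weak-$\ast$ limit point $\nu_n$ satisfies $\bvi_n=s*(g_n\nu_n-A_n)$. Convolution with $s$ or $s_\eta$ is injective on $L^\infty$, because their Fourier transforms have no zeros. So the limit exists. By \eqref{bare} and \eqref{pauli}, the realization $z$ of $\bZ$ satisfies
\begin{equation}
\label{fixedtime}
z=x\src+\kp t\src'+K\nu,\qquad 0\le\nu(y)-\nu(x)\le z(y)-z(x)\quad\text{for }x<y .
\end{equation}
It follows that $\nu=F(z)$ with the admissible map
\[
F_{n,\la}(u):=\inf_{x\in\mathbb Q}\big\{\nu_n(x,\la)+(u-z_n(x,\la))_+\big\}.
\]
By assumption, $\bvi_n(x,0)=q_n(x)$ almost surely. This proves (a). By \eqref{conv}, the $\bvi_{n,\eta}(x,0)$ are deterministic as well.

In Steps 2 and 3, we fix $t$ and assume that, for some $b>0$, all spins outside $[-bm,bm]$ are up in $\omega^m$. Then $z^0_n(x)$ has slope $a_n>0$ for $|x|>b$, and $F$ is unique. By Lemma \ref{lem:height},
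\begin{equation}
\label{vac}
\bvi(x,u)\Omega=\bvi(x,0)\Omega\in\C\Omega\qquad\text{if }|u|\le|t|\text{ and }|x|>b+c|t|.
\end{equation}
For $x_1<-b-c|t|$, we set
\begin{align*}
\hat\bvi(x,u)&:=\bvi(x,u)-\bvi(x_1,0)+\omega(\bvi(x_1,0)),\\
\check\bvi(x,u)&:=\bvi(x,u)-\bvi(x_1,u)+\omega(\bvi(x_1,0))\in\fB_u,
\end{align*}
and we define $\hat\bZ,\hat\bN,\check\bZ,\check\bN$ by \eqref{ZN}. By \eqref{vac}, we have $\hat\bvi\Omega=\check\bvi\Omega=\bvi\Omega$. In particular, the random variable $\check\bvi(x,t)$ does not depend on $x_1$.

{\it Step 2: Conserved quantities.}
Fix $n$, a compact set of rapidities, and a smooth $G:\R\to\R$ whose derivative has compact support. Let $\mR$ be the rectangle over $[-b_1,b_1]$ between the times $0$ and $t$. We choose $b_1$, independently of $\eta$, so large that \eqref{vac} holds on the vertical sides of $\mR$, and that the support of $G'$ lies between $z^0_n(-b_1)$ and $z^0_n(b_1)$.

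We take $x_1$ so negative that an open interval $I\supset[x_1-c|t|,x_1+c|t|]$ lies to the left of the macroscopic supports of all $\bvi(X)$ with $X\in\mR$. Let $P\in\fB$ be the class of the projections onto the all-up configuration in $mI$. Then $P\Omega=\Omega$. By Lemma \ref{lem:height}(c), increments of $\bvi$ which are supported in $I$ annihilate $P$. Hence, for $X\in\mR$, the operator $\hat\bvi(X)$ commutes with $P$, and it agrees with $\check\bvi(X)$ on the range of $P$. We work on this range.

Let $X=(x,u)$ and $Y$ be points of $\mR$ at distance at most $\delta$. The increment $\bvi(Y)-\bvi(X)$ is the image under $\tau^{mu}$ of an observable of norm $O(\delta)$, supported within a macroscopic distance $O(\delta)$ of $x$. Up to a number and an error $O(\delta)$, the operator $\check\bZ_n(X)$ is the image under $\tau^{mu}$ of an observable supported to the left of this region. Therefore,
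\begin{equation}
\label{loccomm}
\big[\hat\bZ_n(X),\hat\bvi(Y)-\hat\bvi(X)\big]=O(\delta^2).
\end{equation}
Writing $G'$ as a Fourier integral and using Duhamel's formula, we infer that
\[
G(\hat\bZ_n(Y))=G(\hat\bZ_n(X))+G'(\hat\bZ_n(X))\big(\hat\bZ_n(Y)-\hat\bZ_n(X)\big)+O(\delta^2).
\]
Moreover, by \eqref{loccomm}, the Jordan product in \eqref{jac} may be replaced by the ordinary one. Loop integrals are not affected by constant shifts of $\bZ_n$ and $\bN_{n,\eta}$. Thus, around a rectangle of diameter $\delta$ with corner $X$,
\[
\oint G(\hat\bZ_n)\,\dd\hat\bN_{n,\eta}=G'(\hat\bZ_n(X))\oint\bZ_n\circ\dd\bN_{n,\eta}+O(\delta^3).
\]
We subdivide $\mR$, use \eqref{jac}, and let $\delta\to0$. This gives
\[
\Big\|\oint_{\partial\mR}G(\hat\bZ_n)\,\dd\hat\bN_{n,\eta}\;\Omega\Big\|\le\|G'\|_\infty\,{\rm area}(\mR)\,\eps_n(\eta).
\]
On the vertical sides, $\dd\hat\bN_{n,\eta}$ acts on $\Omega$ as a number, and $G(\hat\bZ_n)$ acts as the constant $G(\pm\infty)$. These contributions cancel the boundary terms of an integration by parts on the horizontal sides. Hence, the random variable
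\begin{equation}
\label{inv}
\int_{-b_1}^{b_1}\check\bN_{n,\eta}(x,t)\;\dd_xG(\check\bZ_n(x,t))
\end{equation}
differs in $L^2$ by $O(\eps_n(\eta))$ from its deterministic value at time $0$.

{\it Step 3: The fixed point equation.}
The argument of Step 1 applies to the realizations of $\check\bvi(\cdot,t)$. It gives random families $z$ and $\nu$ which satisfy \eqref{fixedtime}, and a random admissible $F^t$ with $\nu=F^t(z)$. The family $z(x)$ is bounded, since $c$ is independent of $n$ for the $\vi_n$. We integrate \eqref{inv} against a function $\chi\in C_c(\R)$ of $\la$ and let $\eta\to1/2$. Since $z_n$ is Lipschitz in $x$, weak-$\ast$ convergence and dominated convergence give, almost surely,
\[
\int\dd\la\,\dd u\;\chi(\la)\,G'(u)\,\big(F^t_{n,\la}(u)-F_{n,\la}(u)\big)=0 .
\]
Taking countably many $\chi$ and $G$, we get $F^t=F$. So $z$ solves \eqref{fix}. By Lemma \ref{lem:comp}, the bounded solution of \eqref{fix} is unique. It is therefore deterministic and independent of the ultrafilter. Since $\bvi\Omega=\check\bvi\Omega$, this proves (b) under the additional assumption.

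{\it Step 4: General states.}
Given $(x,t)$, we choose $b>(c+\pi\kp+1)(|x|+|t|)$ and replace $\omega^m$ by the product of its restriction to $[-bm,bm]$ with $\omega_\uparrow$ outside. This changes neither the law of $\vi_n(mx,mt)$ for large $m$ nor the profile on $[-b,b]$. Let $\tilde F$ be the admissible map of the modified states, and let $z$ be the corresponding solution of \eqref{fix}. Since $|\src'|\le\pi\src$, Lemma \ref{lem:comp} gives
\[
z^0(x-\pi\kp|t|)\le z\le z^0(x+\pi\kp|t|).
\]
Between these bounds, $\tilde F$ agrees with any $F$ as in (a). So $z$ solves \eqref{fix} with $F$, and (b) follows.

It remains to prove (c). By \eqref{lln}, \eqref{bare}, and Lemma \ref{lem:height}, the functions $z$ and $\nu$ are Lipschitz in $(x,t)$, and \eqref{lln2} holds. By Lemma \ref{lem:comp}, $z$ is nondecreasing along every direction with $\dd x\ge\pi\kp|\dd t|$. Hence, $\partial_tz=-v\,\partial_xz$ with $|v|\le\pi\kp$. Since $\nu=F(z)$ with $F$ admissible, we get $0\le\rho^\rh\le\rho^\rt$ and $\partial_t\nu=-v\,\partial_x\nu$ almost everywhere. This gives \eqref{ghd1}. Differentiating \eqref{fix} gives \eqref{ghd2}.
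\end{proof}

\section{NESS heat current}
\label{sec:ness}

In order to apply Theorem \ref{thm:ghd} to the state $\omega_0$, we need the profile of a Gibbs state. It is given by the equations of the thermodynamic Bethe ansatz, see, for example, Takahashi \cite{T}.

\begin{proposition}[Thermal profile]
\label{prop:tba}
For every $\beta\in\R$, the equation
\begin{equation}
\label{tba}
\epsilon=2\pi\kp\beta\,\src+K\log(1+\e^{\epsilon})
\end{equation}
has exactly one solution $\epsilon^\beta$ for which $\epsilon^\beta_n-2\log(n+1)$ is bounded. The KMS state at inverse temperature $\beta$ has a profile which is linear in $x$, and
\begin{equation}
\nu^0=\vt^\beta z^0,\qquad \vt^\beta:=(1+\e^{-\epsilon^\beta})^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
See Appendix \ref{app:tba}.
\end{proof}

We write $\vt^\rL$ and $\vt^\rR$ for the hole fractions $\vt^\beta$ at $\beta_\rL$ and $\beta_\rR$, and $w_\pm:=\max(\pm w,0)$.

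\begin{thm}[Steady heat current]
\label{thm:ness}
For all $\beta_\rL,\beta_\rR\in\R$, the equation
\begin{equation}
\label{w}
w=-\kp\src'+K\big(\vt^\rL w_+-\vt^\rR w_-\big)
\end{equation}
has exactly one bounded solution. As $t\to\infty$, the average $t^{-1}\int_0^t\dd u\;\tau^u(j)$ converges in mean square w.r.t.\ $\omega_0$ to
\begin{equation}
\label{J}
J:=-2\pi\kp g_1\int_\R\dd\la\;s(\la)\,\big(\vt^\rL w_+-\vt^\rR w_-\big)_1(\la).
\end{equation}
In particular, every NESS $\omega_+$ satisfies $\omega_+(j)=J$. If $\beta_\rL\ne\beta_\rR$, the entropy production $(\beta_\rR-\beta_\rL)J$ is strictly positive.
\end{thm}

\begin{remark}
We have $w=v\rho^\rt$ on the ray $x=0$. Modes with positive velocity thus carry the left occupation, and modes with negative velocity the right one. This is the left mover--right mover structure of \cite{AP,A}, and the interaction enters through the last term in \eqref{w}. Similarly, the solution of \eqref{fix} for $\omega_0$ is homogeneous in $(x,t)$, so that $z=\rho^\rt(x-vt)$. The hole fraction is therefore $\vt^\rL$ where $vt>x$ and $\vt^\rR$ where $vt<x$, as predicted in \cite{BCDF,CDY}.
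\end{remark}

\begin{remark}
For the XY chain, we have $K=0$, $\kp=1/\pi$, and $g_1=2$. With $e=2s(\la)$, formula \eqref{J} reduces to the Landauer formula of \cite{AP},
\[
J=\int_{-1}^1\frac{\dd e}{2\pi}\;e\,\Big(\frac1{1+\e^{\beta_\rL e}}-\frac1{1+\e^{\beta_\rR e}}\Big).
\]
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:ness}]
Cutting a bond is a bounded perturbation. Hence, the KMS state of a half chain is normal w.r.t.\ the restriction of the KMS state of the full chain, and it obeys the same laws of large numbers. By Proposition \ref{prop:tba}, the constant sequence $\omega_0$ has a profile, with
\[
F(z)=\vt^\rR z_+-\vt^\rL z_- .
\]
Equation \eqref{w} is \eqref{fix} at $(x,t)=(0,1)$ for $z=-w$.

Next, let $E(x,t):=\sum_{0<y\le x}h_y-\int_0^t\dd u\;\tau^{(x,u)}(j)$, with the sum counted negatively for $x<0$. Energy conservation gives $E(X+Y)=E(X)+\tau^X(E(Y))$. By the Lieb--Robinson bound and \eqref{energy}, Lemma \ref{lem:rigid} applies to $E+2\pi\kp\,\vi_1|_{\la=0}$. Thus,
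\[
\int_0^t\dd u\;\tau^u(j)=2\pi\kp\,\vi_1(0,t)\big|_{\la=0}+o(t).
\]
Since $a_1'$ is odd, \eqref{lln} yields the limit $2\pi\kp g_1\int\dd\la\,s\,F(z)_1=J$.

Finally, let $\beta_\rL<\beta_\rR$, the other case being symmetric. By Lemma \ref{lem:comp}, $\epsilon^{\beta_\rR}\ge\epsilon^{\beta_\rL}$, and \eqref{tba} then shows that $\vt_1^\rR>\vt_1^\rL$ everywhere. Let $z^\rL$ be the solution of \eqref{fix} at $(0,1)$ for the map $z\mapsto\vt^\rL z$. It exists by Theorem \ref{thm:ghd}. By uniqueness, $\vt^\rL$ is even and $z^\rL$ is odd in $\la$. The map $F$ dominates $z\mapsto\vt^\rL z$, so Lemma \ref{lem:comp} gives $z\ge z^\rL$, and
\[
J\ge2\pi\kp g_1\int\dd\la\;s\,F(z^\rL)_1=2\pi\kp g_1\int\dd\la\;s\,(\vt_1^\rR-\vt_1^\rL)\,(z_1^\rL)_+ .
\]
If $z_1^\rL$ vanished identically, we would have $|z^\rL|\le K|z^\rL|$ and hence $z^\rL=0$. This contradicts $\src_1'\ne0$. Therefore, $J>0$.
\end{proof}

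\appendix

\section{Lax operators}
\label{app:lax}

From $S^\mp S^\pm=[\frac{n+1}2]^2-[S^3\pm\frac12]^2$, one checks that $L^{(n)}(\la)$ is unitary for real $\la$. It fixes $v_0\otimes{\uparrow}$. Its derivatives are bounded uniformly in $n$, as is seen from the entries of \eqref{lax}. For $n<p$, it is holomorphic and invertible for $|{\rm Im}\,\la|<1$.

The following facts are all that we take from the theory of integrable systems.

\begin{thm}[Fusion]
\label{thm:fusion}
Let $0\le n,n_1<p$.
\begin{enumerate}
\item[(a)] $L^{(n)}$ satisfies \eqref{I1}.
\item[(b)] There is a matrix $R(\la)$ on $V_n\otimes V_{n_1}$, holomorphic and invertible for $|{\rm Im}\,\la|<1$ and fixing $v_0\otimes v_0$, such that, with $L^\ra=L^{(n)}$ and $L^\rb=L^{(n_1)}$,
\begin{equation}
\label{RLL}
R(\la-\mu)\,L^\ra(\la)L^\rb(\mu)=L^\rb(\mu)L^\ra(\la)\,R(\la-\mu).
\end{equation}
For $n=n_1$, the product $\check R$ of the flip with $R$ satisfies $\check R(0)=1$ and is selfadjoint for imaginary $\la$.
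\item[(c)] Let $\mathsf t_n(\la)$ be the unnormalized trace over $V_n$ of $L^{(n)}_k(\la+\la_k)\cdots L^{(n)}_1(\la+\la_1)$. For $n\ge1$ and all real $\la_1,\dots,\la_k$,
\begin{equation}
\label{Tsystem}
\mathsf t_n(-\ii/2)\,\mathsf t_n(\ii/2)=\prod_{l=1}^kd_n(\la_l)+\mathsf t_{n-1}(0)\,\mathsf t_{n+1}(0).
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
See Kulish {\it et al.} \cite{KRS}, Jimbo \cite{J}, and Kirillov and Reshetikhin \cite{KR}. We only comment on the form in which the results are stated. Assertion (a) is the derivative, at coinciding rapidities, of the Yang--Baxter relation with the six-vertex matrix $\check R(\la)=1-\ii\la h_x/\kp+O(\la^2)$. In (b), the fused matrix has the denominators $[k+\ii\la]$ with $k=|n-n_1|/2+1,\dots,(n+n_1)/2$, and its inverse is obtained by reversing $\la$. Since $1\le k\le p-1$, both are regular in the strip. For imaginary argument, $\check R^\ast$ solves the same equation \eqref{I2} as $\check R$, with the same normalization. The two agree for generic parameters by uniqueness, and for all parameters by continuity. The fusion relation (c) is a rational identity which holds for every $\gamma$.
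\end{proof}

For finite $p$, we have $[p]=0$, $[p-k]=[k]$, and $[u-p]=-[u]$. Hence, $v_0$, $v_p$, and the span of the other basis vectors reduce $L^{(p)}$, and \eqref{lax} gives
\begin{equation}
\label{Vp}
L^{(p)}\simeq\sigma_3\oplus(-\sigma_3)\oplus\big(-d_{p-1}^{-1}L^{(p-2)}\big).
\end{equation}
Here, $\pm\sigma_3$ are normalized impurities with $V=\C$ and height zero. The pair $(L^{(n)},\sigma_3)$ satisfies \eqref{RLL} with $Rv_k=(-1)^kv_k$.

\section{Height observables}
\label{app:height}

\begin{proof}[Proof of Lemma \ref{lem:height}]
We use two copies of the impurity and the following observation. If $B_1$ acts trivially on $V^\rb$, and $B_2$ acts trivially on $V^\ra$, then
\begin{equation}
\label{obs}
\|B_1-\tr_{V^\ra}B_1\|\le2\|B_1-B_2\|.
\end{equation}

{\it Space direction.} The relation \eqref{I2} carries over to $T=T[x,y)$. We differentiate it w.r.t.\ $\la$ at $\la=\mu$. With $k:=\check R'(0)$, this gives $(T^\ra)'T^\rb-T^\ra(T^\rb)'=[T^\ra T^\rb,k]$, and so
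\[
\big\|(T^\ra)^{-1}(T^\ra)'-(T^\rb)'(T^\rb)^{-1}\big\|\le2\|k\|.
\]
By \eqref{obs}, uniformly in the length of the interval,
\begin{equation}
\label{space}
\|\Phi_x(y,0)-Q[x,y)\|\le C.
\end{equation}

{\it Time direction.} By Duhamel's formula,
\[
\Theta:=\Phi_0(0,t)=-\frac1{2\pi}\int_0^t\dd u\;\e^{\ii u(H+M_0)}\,M_0'\,\e^{-\ii u(H+M_0)}.
\]
By the Lieb--Robinson bound \cite{LR}, there is an $r\le c(1+|t|)$ such that $\Theta$ changes by at most $1$ in norm if $H$ is restricted to $[-r,r]$, or if a second impurity is added at $\pm r$. Here, $c$ depends only on $\Delta$ and on bounds for $L'$ and $L''$.

Let $M^{\ra\rb}$ be the operator \eqref{M} at $x=0$ for the product $L^\ra(\la)L^\rb(\mu)$, with the prime read as $\partial_\la+\partial_\mu$. The two forms in \eqref{M} give
\[
M^{\ra\rb}=M_0^\rb+(L_0^\rb)^{-1}M_0^\ra L_0^\rb=M_0^\ra+L_{-1}^\ra M_0^\rb(L_{-1}^\ra)^{-1}.
\]
We now set $T^\ra:=T^\ra[-r,0)$ and $T^\rb:=T^\rb[0,r)$. These two unitaries commute. By \eqref{move}, either of them separates the impurities,
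\begin{equation}
\label{sep}
H+M^{\ra\rb}=(T^\rb)^{-1}(H+M_0^\ra+M_r^\rb)\,T^\rb=T^\ra(H+M_{-r}^\ra+M_0^\rb)(T^\ra)^{-1}.
\end{equation}
By \eqref{I2}, the matrix $\check R(\la-\mu)$ intertwines $M^{\ra\rb}(\la,\mu)$ and $M^{\ra\rb}(\mu,\la)$. Differentiating at $\la=\mu$, we get
\[
(T^\rb)^{-1}(M_0^\ra)'\,T^\rb-T^\ra(M_0^\rb)'(T^\ra)^{-1}=[H+M^{\ra\rb},k].
\]
We evolve this identity with $H+M^{\ra\rb}$ and integrate over $[0,t]$. The right side is a time derivative, so its integral has norm at most $2\|k\|$. On the left side, we use \eqref{sep} and the choice of $r$. After conjugation with $(T^\ra)^{-1}T^\rb$, the result is
\[
\big\|(T^\ra)^{-1}\Theta^\ra T^\ra-T^\rb\Theta^\rb(T^\rb)^{-1}\big\|\le C .
\]
Let $\phi(t)$ be $\tr_V(T[-r,0)^{-1}\Theta\,T[-r,0))$ with $H$ restricted to $[-r,r]$. By \eqref{obs},
\begin{equation}
\label{time}
\big\|T[-r,0)^{-1}\Theta\,T[-r,0)-\phi(t)\big\|\le C .
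\end{equation}

{\it Conclusion.} We set $\vi(x,t):=Q[0,x)+\tau^{(x,0)}(\phi(t))$. The increments $\Phi_y(x,0)-\Phi_y(0)$ and $\Phi_y(x,t)-\Phi_y(x,0)$ are translates of the operators in \eqref{space} and \eqref{time}, conjugated by monodromies over sites further to the left. These monodromies commute with the respective scalar approximations. This gives (a), after enlarging $c$. Assertion (b) follows from (a), \eqref{cocycle}, and \eqref{far}. If the impurity is normalized, then $M_y$ annihilates $v\otimes\Omega_\uparrow$, and $U_y(X)$ maps this vector to a multiple of itself which is independent of $\la$. So $\Phi_y(X)$ annihilates it, and (c) follows from (a).
\end{proof}

The next lemma says that the charges determine their currents.

\begin{lemma}[Rigidity]
\label{lem:rigid}
Let $f:\Z\times\R\to\fA$ be such that, up to errors of bounded norm, $f(X)$ is supported in $[-c|X|,c|X|]$, $f(X+Y)=f(X)+\tau^X(f(Y))$, and $\omega_\uparrow(f(X))=0$. If $f(x,0)=o(|x|)$, then $f(X)=o(|X|)$. This holds uniformly in parameters if the hypotheses do.
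\end{lemma}

\begin{proof}
Let $x:=\lceil3c(1+|t|)\rceil$. Expanding $f(x,t)$ in the two possible ways gives
\[
\tau^{(x,0)}(f(0,t))-f(0,t)=\tau^t(f(x,0))-f(x,0)+O(1)=o(|t|).
\]
Up to bounded errors, the two terms on the left have disjoint supports. Taking the partial expectation in $\omega_\uparrow$ over the support of the first one, we get $f(0,t)=o(|t|)$. The assertion follows from the cocycle relation.
\end{proof}

\begin{lemma}[Products]
\label{lem:prod}
Let $L^\ra$ and $L^\rb$, not necessarily unitary, each satisfy \eqref{I1} and \eqref{I2}. Let them satisfy \eqref{RLL} with some $R$ which is smooth and invertible near $0$. Then $L^\ra L^\rb$ satisfies \eqref{I1} and \eqref{I2}. If $L^\ra$ and $L^\rb$ are normalized impurities, so is their product, and its height is $\vi^\ra+\vi^\rb+o(|X|)$.
\end{lemma}

\begin{proof}
The relation \eqref{I1} follows from the Leibniz rule. For \eqref{I2}, we exchange the two middle factors of $L^\ra(\la)L^\rb(\la)L^\ra(\mu)L^\rb(\mu)$ by means of $R(\mu-\la)^{-1}$, apply the two matrices $\check R(\la-\mu)$, and exchange the middle factors again by means of $R(\la-\mu)$. The composite intertwiner equals $1$ at $\la=\mu$.

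For the monodromies on $[0,x)$, set $D:=(2\pi\ii)^{-1}T^{-1}T'$. The product has $D=D^\rb+(T^\rb)^{-1}D^\ra T^\rb$. Differentiating \eqref{RLL} for the monodromies w.r.t.\ $\la$ gives $(T^\rb)^{-1}D^\ra T^\rb=R(0)^{-1}D^\ra R(0)+O(1)$. By \eqref{space}, the charges therefore add up to within $O(1)$. Now apply Lemma \ref{lem:rigid}.
\end{proof}

\section{Comparison principle}
\label{app:comp}

\begin{lemma}[Comparison]
\label{lem:comp}
If $u\ge0$ is bounded and $u\le Ku$, then $u=0$. Moreover, let $z=f+KF(z)$ and $\tilde z=\tilde f+K\tilde F(\tilde z)$ with $f\ge\tilde f$, admissible $F\ge\tilde F$, and bounded $z-\tilde z$. Then $z\ge\tilde z$.
\end{lemma}

\begin{proof}
Let $b_0:=0$ and $b_n:=g_n\|u_n\|_\infty$. Since $\int s=1/2$, the sequence $b_n\ge0$ is convex. For $p=\infty$, it is bounded. For finite $p$, it satisfies $b_{p-1}\le b_{p-2}$. In both cases, it is nonincreasing and hence zero. For the second assertion, take $u:=(\tilde z-z)_+$.
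\end{proof}

\section{Thermal profile}
\label{app:tba}

The passage from \eqref{Tsystem} to \eqref{tba} follows Kuniba {\it et al.} \cite{KSS}. It requires that certain functions have no zeros in a strip. Here, this is a consequence of the unitarity of the resonant impurity.

\begin{proof}[Proof of Proposition \ref{prop:tba}]
We use the following results of Araki \cite{Ar1,Ar2}. The KMS state $\omega_\beta$ is unique, translation invariant, and clustering, and it is the limit of the Gibbs states of the open chain Hamiltonians $H_I$. Local observables are entire analytic for $\tau$. For a local $M\in\End(V)\otimes\fA$, the Dyson series of $\e^{-\beta(H_I+M)/2}\e^{\beta H_I/2}$ converges in norm, uniformly in $I$, and has a limit as $I\uparrow\Z$. Hence,
\[
\psi_M(B):=\lim_{I\uparrow\Z}\,{\rm Tr}\big(B\,\e^{-\beta(H_I+M)}\big)\big/\,{\rm Tr}\,\e^{-\beta H_I}
\]
exists and is entire in $M$, where only the first trace includes $V$. For selfadjoint $M$, this functional is positive and normal w.r.t.\ $\tr_V\otimes\omega_\beta$, and
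\begin{equation}
\label{free}
|\log\psi_M(1)-\log\dim V|\le|\beta|\,\|M\|.
\end{equation}

{\it Partition functions.} For an invertible solution $L$ of \eqref{I1}, let $\Lambda(L):=\psi_{M_0}(1)$. This number is invariant under constant similarities of $V$ and additive under direct sums. It is also multiplicative under products. Indeed, \eqref{sep} does not require unitarity, and it shows that $\Lambda(L^\ra L^\rb)=\psi_{M_0^\ra+M_r^\rb}(1)$ for all $r$. As $r\to\infty$, the Dyson series factorizes in norm, and clustering gives $\Lambda(L^\ra)\Lambda(L^\rb)$. Moreover, $\Lambda(d_n^{\pm1})=\e^{\mp\beta e_n}$ with $e_n:=2\pi\kp a_n$, and $\Lambda(\pm\sigma_3)=1$ because this twist can be rotated away in an open chain.

Let $\Lambda_n(\xi):=\Lambda(L^{(n)}(\xi))$ for $1\le n<p$. This function is bounded and holomorphic near $|{\rm Im}\,\xi|\le1/2$ and positive on $\R$. We have $|\Lambda_n(\la\pm\ii\eta)|^2=\Lambda(L^{(n,\eta)}(\la))$. By \eqref{free} and Lemma \ref{lem:res}(a), this is bounded below uniformly in $\eta$ and $\la$. So $\log|\Lambda_n|$ is bounded and harmonic in the strip. We set
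\[
\epsilon_n:=\beta e_n+\log\Lambda_{n-1}+\log\Lambda_{n+1},
\]
omitting the indices $0$ and $p$. The summands of \eqref{split} on which $\Pi=k/g_n$ have the total partition function
\begin{equation}
\label{weights}
\binom{g_n}{k}\,\e^{-\beta e_n}\,\e^{k\epsilon_n},\qquad 0\le k\le g_n .
\end{equation}
Therefore, $|\Lambda_n(\cdot\pm\ii/2)|^2=\e^{-\beta e_n}(1+\e^{\epsilon_n})^{g_n}$, and Poisson's formula for the strip gives
\[
\log\Lambda_n=s*\big(g_n\log(1+\e^{\epsilon_n})-\beta e_n\big).
\]
Together with \eqref{bare}, this is \eqref{tba}. The growth condition follows from \eqref{free}, and uniqueness from Lemma \ref{lem:comp}.

{\it Charge densities.} For an impurity $L$, Lemma \ref{lem:height}(b) and clustering show that $Q[0,x)/x$ converges in mean square w.r.t.\ $\omega_\beta$ to a number $\varrho(L)$. So $\omega_\beta$ has a linear profile. By normality, the expectations in the state $\psi_{M_0}/\Lambda(L)$ have the same limit. By \eqref{move}, $\psi_{M_0}(T[0,y)^{-1}B\,T[0,y))=\psi_{M_y}(B)$. Hence, all $x$ terms in the Leibniz expansion of $\Phi_0(x,0)$ have the same expectation, and \eqref{space} gives
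\[
\varrho(L)=\psi_{M_0}(L_0^{-1}L_0')\big/\big(2\pi\ii\,\Lambda(L)\big).
\]
This expression is continuous in $(L,L')$. For a direct sum, it is the mean of the densities of the summands, weighted with their partition functions. We apply it to $L^{(n,\eta)}$ and let $\eta\to1/2$. By the heights found in the proof of Lemma \ref{lem:slow}, the density of $N_{n,\eta}$ converges boundedly to that of $Z_n$, multiplied by the mean of $k/g_n$ w.r.t.\ the weights \eqref{weights}. This mean is $(1+\e^{-\epsilon_n})^{-1}$. Hence, $\nu^0=\vt^\beta z^0$.
\end{proof}

\end{document}
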